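\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{mainremark}{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\sst}{\mathrm{ss}}
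\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Low degree cohomology of moduli of $p$-adic shtukas.]{On the low degree cohomology of moduli spaces of $p$-adic shtukas and local Shimura varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the description of the geometric connected components of moduli spaces of $p$-adic shtukas is the degree zero case of a Lefschetz theorem for the period morphism.
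Let $(G,b,\mu)$ be HN-irreducible, with $G$ any reductive group over $\Q_p$.
At every level, each geometric component has the intersection cohomology of the Schubert variety in a range of degrees.
Up to constants, the length of this range is the least distance between the Hodge and Newton polygons.
For $\GL_n$ and sufficiently regular data we determine the range to within one degree.
We also prove that the first cohomology group vanishes, at all levels, for a large class of basic local Shimura varieties.
\end{abstract}

\maketitle
\tableofcontents

\subsection*{Introduction.}
Local Shimura varieties were predicted by Rapoport and Viehmann \cite{RV14}.
Scholze and Weinstein constructed them as the minuscule members of the family of moduli spaces of $p$-adic shtukas \cite{SW20}.
The main theorem of Gleason's article \cite{Gle21} says that, for HN-irreducible data with unramified group, their geometric connected components are governed by class field theory.
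In particular, only abelian representations occur in degree $0$.
The aim of this article is to compute the cohomology in the following degrees, for as long as it stays this simple.

We fix the setting.
Let $(G,b,\mu)$ be a $p$-adic shtuka datum over $\Q_p$ with reflex field $E$, and assume that $G$ is not a torus.
We write $\Sht_K$ for the base change to $\mathbb C_p$ of the moduli space of level $K\subseteq G(\Q_p)$, and $\Sht_\infty$ for the limit of the tower.
The group $G(\Q_p)\times G_b(\Q_p)\times W_E$ acts on $\Sht_\infty$.
The Grothendieck--Messing period morphism
\[\pi_{\on{GM}}:\Sht_K\to \Gr_{\leq\mu}\]
is an \'etale map to a Schubert variety in the $B_{\on{dR}}^+$-Grassmannian.
Let $G(\Q_p)_\circ$ be the cokernel of $G^\scn(\Q_p)\to G(\Q_p)$.

We compare two numbers.
For a Galois orbit $i$ of simple roots, let $\omega_i$ be the sum of the corresponding fundamental weights, and put
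\[c(b,\mu)=\min_i\,\langle\omega_i,\mu-\nu_b\rangle .\]
For $\GL_n$ this is the least vertical distance between the Hodge and Newton polygons at the abscissae $1,\dots,n-1$.
The datum is HN-irreducible exactly when $c(b,\mu)>0$.
Next, fix a prime $\ell\neq p$, and let $\IH^*$ denote intersection cohomology with $\Q_\ell$-coefficients, starting in degree $0$.
For local Shimura varieties this is ordinary cohomology.
The \emph{connectivity} $r(b,\mu)$ is the largest $r$ with the following property: for every $K$ and every connected component $X$ of $\Sht_K$, the map
\[\pi_{\on{GM}}^*:\IH^j(\Gr_{\leq\mu})\to \IH^j(X)\]
is bijective for $j<r$ and injective for $j=r$.

\begin{maintheorem}\label{thm:main}
Let $(G,b,\mu)$ be HN-irreducible, with $G$ an arbitrary reductive group over $\Q_p$ that is not a torus. Then the following hold.
\begin{enumerate}
\item The action of $G(\Q_p)$ makes $\pi_0(\Sht_\infty)$ a $G(\Q_p)_\circ$-torsor.
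\item There is $\varepsilon>0$, depending only on the Dynkin types of the absolutely simple factors of $G^\ad$, such that
\[\varepsilon\cdot c(b,\mu)\ \leq\ r(b,\mu)\ \leq\ \varepsilon^{-1}\cdot(c(b,\mu)+1).\]
\end{enumerate}
\end{maintheorem}

\begin{mainremark}
The center of $G(\Q_p)$ has finitely many orbits on $\pi_0(\Sht_K)$. So for $j<r(b,\mu)$ the cup product is an isomorphism
\[\IH^j(\Gr_{\leq\mu})\otimes \varinjlim_K H^0(\Sht_K)\xrightarrow{\ \simeq\ }\varinjlim_K\IH^j(\Sht_K).\]
It is equivariant for $G(\Q_p)\times G_b(\Q_p)\times W_E$, where the first two groups act trivially on $\IH^j(\Gr_{\leq\mu})$.
If $G^\der=G^\scn$, part (1) identifies $\pi_0(\Sht_\infty)$ with the corresponding set for $G^\ab$.
The actions on that set are given by the determinant and by the reciprocity map, as in \cite{Gle21}.
Thus those formulas describe the cohomology in the whole range.
\end{mainremark}

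For $\GL_n$ and sufficiently regular $\mu$ we find the optimal constant.

\begin{maintheorem}\label{thm:GLn}
Let $G=\GL_n$ and $\mu=(\mu_1\geq\dots\geq\mu_n)$, and suppose that $c=c(b,\mu)>0$.
\begin{enumerate}
\item If $\mu_1-\mu_2$ and $\mu_{n-1}-\mu_n$ are at least $\lfloor c\rfloor$, then $r(b,\mu)\geq 2\lfloor c\rfloor$.
\item If $c$ is attained at a break point $i$ of the Newton polygon and $\mu_i-\mu_{i+1}>c$, then $c$ is an integer and $r(b,\mu)\leq 2c+1$.
\end{enumerate}
\end{maintheorem}

For basic $b$ we have explicit bounds for all groups.
On each $\Q_p$-simple factor of $G^\ad$, sum $\langle\alpha,\mu\rangle$ over the absolute simple roots $\alpha$ of that factor. Let $\|\mu\|$ be the least of these sums.
We say that a factor is of \emph{inner type $A$} if it is an inner form of some $\on{Res}_{F/\Q_p}\on{PGL}_n$.

\begin{maintheorem}\label{thm:basic}
Let $(G,b,\mu)$ be HN-irreducible with $b$ basic.
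\begin{enumerate}
\item We have $r(b,\mu)\geq\|\mu\|$.
\item Suppose that $\mu$ is minuscule, that no $\Q_p$-simple factor of $G^\ad$ is of inner type $A$, and that for no factor the flag variety of $\mu$ is a projective space. Then $r(b,\mu)\geq2$. In particular, $H^1(X,\Q_\ell)=0$ for every geometric component $X$ of the local Shimura variety, at every level.
\end{enumerate}
\end{maintheorem}

\begin{mainremark}
For example, let $G=\on{Res}_{F/\Q_p}\GL_2$, with $\mu$ minuscule and non-central at $k$ embeddings of $F$.
Below the middle degree, every component of the basic tower has the cohomology of $(\bbP^1)^k$.
Part (2) applies to the basic Rapoport--Zink towers for $\on{GSp}_{2g}$ with $g\geq2$, and for unitary groups of signature $(a,a')$ with $a,a'\geq2$.
Some exception is necessary, since the Drinfeld tower has non-zero $H^1$.
For minuscule $\mu$, our lower bounds also hold with $\Z/\ell^m$-coefficients, for all $\ell$ outside a finite set depending only on $G$.
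\end{mainremark}

\begin{mainremark}
We do not determine $r(b,\mu)$ exactly.
We do not know whether $r(b,\mu)\geq 2c(b,\mu)$ for all split groups, with no regularity assumption.
Nor do we know whether, for basic local Shimura varieties of absolutely simple groups, $r(b,\mu)$ is at least the rank of the corresponding Hermitian symmetric domain, as the global vanishing theorems \cite{VZ84} suggest.
Theorem \ref{thm:basic}(2) is a first case of the latter, and is a local analogue of Matsushima's theorem \cite{Mat62}.
\end{mainremark}

Let us compare with earlier work.
The components of the Lubin--Tate tower were found by de Jong \cite{dJ95} and Strauch \cite{Str08}, and those of unramified Rapoport--Zink towers by Chen \cite{Che14}.
Gleason \cite{Gle21} treats all unramified groups.
Gleason, Lim and Xu \cite{GLX22} prove Theorem \ref{thm:main}(1) when $G^\ad$ has no anisotropic factor, using the connectedness of period domains due to Gleason and Louren\c{c}o \cite{GL22}.
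We take these last two results as inputs.
Our induction passes through anisotropic inner forms even when $G=\GL_n$, so we also supply that case of part (1).
In positive degrees, the general results known to us concern the supercuspidal or the generic part of the cohomology, see for instance \cite{IM10,Kos21,HKW22,HJ24}.
Here we describe whole cohomology groups, in a range that does not depend on the level.

We now sketch the proof of the lower bound.
Let $\cB$ be the stack of $G$-bundles on the Fargues--Fontaine curve with fixed determinant.
The failure of $\pi_{\on{GM}}^*$ to be an isomorphism is measured by the stalk at $b$ of a Hecke operator applied to a complex $\cN$ on $\cB$.
Up to bounded torsion $R\Gamma_c(\cB,\cN)=0$, so we think of $\cN$ as a function of mean zero.
We write $\mu$ as a sum of fundamental coweights and apply the corresponding operators one at a time.
The connectedness theorem implies that each of them lowers the perverse degree of a complex of mean zero by one.
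This gives Theorem \ref{thm:basic}(1).
For general $b$, we show that a generic modification moves a bundle towards the semistable locus, and that the other modifications pay for their deviation in codimension.
This scheme, a spectral gap combined with a non-divergence estimate, is borrowed from homogeneous dynamics \cite{COU01,EM04}.
The computation of $R\Gamma_c(\cB,-)$ by strata follows Atiyah and Bott \cite{AB83}, and rests on a result of Hamann and Imai \cite{HI24}.

In \S\ref{sec:mod} we prove the dimension estimates and Theorem \ref{thm:main}(1).
In \S\ref{sec:hecke} we introduce the Hecke operators.
The basic case is treated in \S\ref{sec:basic}, the general case in \S\ref{sec:general}, and the upper bounds in \S\ref{sec:upper}.
In \S\ref{sec:H1} we prove Theorem \ref{thm:basic}(2).

\section{Notation.}\label{sec:notation}
Let $C=\mathbb C_p$. We use $C'$ and $C''$ for complete algebraically closed extensions of $C$.
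All v-stacks are over $*=\on{Spd}C$.
All modifications take place at the divisor $\infty$ given by the untilt, which has local equation $\xi$.

Root data are those of the quasi-split inner form of $G$, with maximal torus $T$.
Let $\Delta$ be the set of Galois orbits of simple roots, and let $\fa$ be the space of Galois invariants in $X_*(T^\ad)_\Q$.
A rational cocharacter $\eta$ has a Galois average $\bar\eta\in\fa$.
We use the coordinates $\bar\eta_i=\langle\omega_i,\eta\rangle$ for $i\in\Delta$, we order $\fa$ coordinatewise, and we let $\one=(1,\dots,1)$.
We put $\eta^*=-w_0\eta$, $d_\eta=\langle2\rho,\eta\rangle=2\sum_i\bar\eta_i$ and $d_b=d_{\nu_b}$.
A \emph{break} of a dominant $\eta\in\fa$ is an orbit $i$ with $\langle\alpha,\eta\rangle>0$ for $\alpha\in i$.
By Langlands' lemma, for every $\eta\in\fa$ there is a least dominant $\eta^+\geq\eta$, and $\eta^+_i=\eta_i$ at every break $i$ of $\eta^+$.

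Let $\Lambda=\Z/\ell^m$. We use the six functors of \cite{Sch17,GHW22} and ignore Tate twists.
For dominant $\lambda$ let $j_\lambda:\Gr_\lambda\to\Gr_{\leq\lambda}$ be the open cell, and put
\[\cS_\lambda=({}^pj_{\lambda!}\Lambda[d_\lambda])[d_\lambda].\]
This is a shift of an object of the Satake category \cite[\S VI.7]{FS21}.
It equals $\Lambda[2d_\lambda]$ on $\Gr_\lambda$, and on $\Gr_{\lambda'}$ it lies in degrees $\leq-d_\lambda-d_{\lambda'}$.
For $X$ \'etale over $\Gr_{\leq\mu}$, the complex $R\Gamma(X,\mathbb D\cS_\mu)$ is the $\Lambda$-dual of $R\Gamma_c(X,\cS_\mu)$. We set
\[\IH^j(X)=\big(\varprojlim_m H^j(X,\mathbb D\cS_\mu)\big)[1/\ell].\]
The groups in the limit are profinite, so this limit is exact.

We use the $\ell$-cohomological dimension of \cite[\S2.1]{GL22}.
Thus $\dim Z\leq d$ means that, after any base change, $!$-pushforward from $Z$ sends $D^{\leq0}$ to $D^{\leq2d}$.
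By loc.\ cit., dimension is subadditive in fibrations, is additive along cohomologically smooth surjections, and can be bounded stratum by stratum.
A connected, partially proper, cohomologically smooth diamond stays connected after removing a closed subset of smaller dimension \cite[Corollary 4.11]{Han21}.

\section{Modifications of $G$-bundles.}\label{sec:mod}

\subsection{Bundles with fixed determinant.}\label{sec:reduction}
Suppose first that $G^\der=G^\scn$.
Let $\Sht^+$ be a fiber of the determinant map from $\Sht_\infty$ to the infinite level space of $G^\ab$.
It is a torsor under $J=G^\scn(\Q_p)$ over the admissible locus in $\Gr_{\leq\mu}$.
Different fibers are translates of each other under $G(\Q_p)$.

A map of data $G'\to G$ that is an isomorphism on adjoint groups identifies the Schubert varieties and the admissible loci. It makes $\Sht_{G,\infty}$ the pushout of $\Sht_{G',\infty}$ along $G'(\Q_p)\to G(\Q_p)$ \cite[Propositions 3.1.1, 3.1.2]{PR24}.
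Every datum receives such a map from one with simply connected derived group, by a z-extension.
Two data of the latter kind with the same adjoint datum receive such maps from a third, namely the neutral component of their fiber product over $G^\ad$.
So, up to an automorphism of $J$, the torsor $\Sht^+$ depends only on the adjoint datum.
It is therefore the product of the torsors attached to the $\Q_p$-simple factors, and for every $G$ we have
\begin{equation}\label{eq:push}
\Sht_\infty=\Sht^+\times^{J}G(\Q_p).
\end{equation}
In particular, $\Sht_K$ is a disjoint union of quotients of $\Sht^+$ by compact open subgroups of $J$.

We may thus study one simple factor at a time, and choose the center to be connected.
Then $G$ is the twist of its quasi-split form by a basic element, and twisting identifies the two stacks of bundles compatibly with modifications \cite[\S III.4]{FS21}.
The trivial bundle becomes a semistable one.

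\emph{From now on $G$ is quasi-split with connected center, $G^\der=G^\scn$, and $G^\ad$ is $\Q_p$-simple. In inner type $A$ we take $G=\on{Res}_{F/\Q_p}\GL_n$.}

Every non-central dominant $\lambda$ now has $\bar\lambda_i>0$ for all $i$.
We call $\lambda\in X_*(T)$ \emph{fundamental} if it lifts a fundamental coweight of $G^\ad$.
Since the center is connected, a non-central dominant $\mu$ is a sum of $\|\mu\|$ fundamental cocharacters.

For $\kappa\in\pi_1(G)_{\on{Gal}}=B(G^\ab)$, let $\cB=\cB_\kappa$ be the fiber of $\Bun_G\to\Bun_{G^\ab}$ over the bundle attached to $\kappa$.
It is a $G^\ab(\Q_p)$-torsor over a connected component of $\Bun_G$.
The kernel of $G_b\to G^\ab$ is an inner form of a Levi subgroup of $G^\scn$.
Its fundamental group is a permutation module, so its Galois $H^1$ vanishes.
Hence $G_b(\Q_p)\to G^\ab(\Q_p)$ is surjective, and we let $J_b$ be its kernel.
It follows that $\cB$ has the same topological space as that component of $\Bun_G$. By \cite[\S III.5]{FS21}, its strata are
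\[\cB^b=[*/\widetilde J_b],\qquad \widetilde J_b=\widetilde G_b^{>0}\rtimes J_b .\]
Here $\widetilde G_b^{>0}$ is a successive extension of positive Banach--Colmez spaces, of total dimension $d_b$, and $\dim\cB^b=-d_b$.
The basic stratum is open and dense, and we write it as $\cB^\sst=[*/J]$.
Given a map $W\to\cB$ and a compact open $K\subseteq J$, we let $W^\sst$ and $W_K$ be the pullbacks of $\cB^\sst$ and of $[*/K]$.

We write $\Gr_{\leq\lambda}(b)$ for the Schubert variety regarded as the space of modifications $\cE'\dashrightarrow\cE_b$ bounded by $\lambda$.
It maps to $\cB_{\kappa(b)-\lambda}$.
We let $\Gr_\lambda(b)^{b'}$ be the locus in the open cell where $\cE'\simeq\cE_{b'}$, and we put
\[X_K(b,\lambda)=\Gr_{\leq\lambda}(b)_K,\qquad X^\circ_K(b,\lambda)=\Gr_{\lambda}(b)_K.\]
The quotients of $\Sht^+$ are the spaces $X_K(b,\mu)$.

\subsection{The generic modification.}
We use the following result of Gleason and Louren\c{c}o. It holds for every quasi-split group, and we will apply it to Levi subgroups.

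\begin{theorem}[{\cite[Theorem 3.2 and its proof]{GL22}}]\label{thm:GL}
If $\bar\nu_b\leq\bar\lambda$, then $\Gr_{\leq\lambda}(b)^\sst$ is connected, and its complement has dimension less than $d_\lambda$.
\end{theorem}

Let $L$ be a standard Levi subgroup containing the centralizer of $\nu_b$.
Let $Q$ be the parabolic with Levi $L$ that contains the Harder--Narasimhan parabolic of $\cE_b$. It is opposite to the standard one.
The bundle $\cE_b$ comes from an $L$-bundle with Newton point $\nu_b$.
The cell $\Gr_\lambda(b)$ is an iterated affine bundle over a flag variety.
Let $\Gr_{Q,\lambda}(b)$ be the preimage of the open $Q$-orbit. It is an $L^+Q$-orbit whose complement has smaller dimension.
Its points are modifications of $Q$-bundles, and passing to the Levi quotient gives a cohomologically smooth surjection
\begin{equation}\label{eq:levi}
\Gr_{Q,\lambda}(b)\to\Gr_{L,\lambda}(b)
\end{equation}
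of dimension $\langle2\rho-2\rho_L,\lambda\rangle$, see \cite[\S3]{GL22}.

\begin{lemma}\label{lem:generic}
Let $b\in B(G)$ and let $\lambda$ be dominant and non-central.
\begin{enumerate}
\item Outside a closed subset of $\Gr_\lambda(b)$ of dimension less than $d_\lambda$, the Newton point of $\cE'$ has image $(\bar\nu_b-\bar\lambda)^+$ in $\fa$. If $b$ is not basic, this is strictly less than $\bar\nu_b$.
\item If $\cE_{b'}$ occurs in $\Gr_{\leq\lambda}(b)$, then $\bar\nu_{b'}\leq\bar\nu_b+\bar\lambda^*$.
\item If $d_b=1$, then $\Gr_\lambda(b)^\sst$ is non-empty.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\eta=\bar\nu_b-\bar\lambda$ and let $L$ be the centralizer of $\eta^+$.
Then $\eta^+-\eta$ is a non-negative combination of simple coroots of $L$.
For a simple root $\alpha$ outside $L$ we get
\[\langle\alpha,\bar\nu_b\rangle\geq\langle\alpha,\eta\rangle\geq\langle\alpha,\eta^+\rangle>0,\]
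so $L$ contains the centralizer of $\nu_b$.
Since $\eta^+$ is central in $L$, Theorem \ref{thm:GL} applies to $(L,b,\lambda)$.
By \eqref{eq:levi}, outside a closed subset of smaller dimension, $\cE'$ has a reduction to $Q$ whose Levi quotient is semistable with Newton point $\eta^+$.
As $\eta^+$ is dominant with centralizer $L$, this is the Harder--Narasimhan reduction.
Moreover $\eta^+\leq\bar\nu_b$, and the inequality is strict at every break of $\eta^+$. If there is no break, then $\eta^+=0$.
This proves (1).

For (2), let $V$ be the representation of $G$ whose highest weight $\chi$ is a positive multiple of $\omega_i$.
We have an inclusion $\cE_b(V)(-\langle\chi,\lambda^*\rangle\infty)\subseteq\cE_{b'}(V)$ of bundles of the same rank.
Comparing least slopes gives $\langle\chi,\nu_{b'}\rangle\leq\langle\chi,\nu_b+\lambda^*\rangle$.

For (3), let $M$ be the maximal Levi attached to $i$, and write $2\rho-2\rho_M=n_i\omega_i$.
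Then $n_i\bar\nu_{b,i}\leq d_b=1$, while $n_i\bar\lambda_i$ is a positive integer.
So $\bar\nu_b\leq\bar\lambda$, and Theorem \ref{thm:GL} applies.
\end{proof}

\subsection{The cost of the other modifications.}
For a non-central dominant $\lambda$ we put
\[t_\lambda(b,b')=\min_{\lambda'\leq\lambda}\Big(\tfrac12(d_\lambda+d_{\lambda'})-\dim\Gr_{\lambda'}(b)^{b'}\Big).\]
We only consider the finitely many $b'$ that occur in $\Gr_{\leq\lambda}(b)$. For these, $t_\lambda(b,b')$ is a non-negative integer.
Let $N=1$ in inner type $A$.
In the other types let $N$ be the largest coordinate of $\bar\lambda+\bar\lambda^*$, as $\lambda$ runs over the fundamental cocharacters.

\begin{proposition}\label{prop:cost}
Write $t=t_\lambda(b,b')$. Then the following hold.
\begin{enumerate}
\item $t\geq d_{b'}-d_b$.
\item If $b$ is not basic, then $2t\geq d_{b'}-d_b+1$.
\item If $\lambda$ is fundamental, then $\bar\nu_{b'}\leq(\bar\nu_b-\bar\lambda)^++tN\one$.
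\end{enumerate}
\end{proposition}

The value $N=1$ in type $A$ depends on the following lemma.

\begin{lemma}\label{lem:fat}
Let $Y$ be a flag variety of dimension $d$ over $C$, covered by open affine spaces $\bbA^d$.
Let $Z\subseteq Y$ be a closed generalizing subset with $\dim Z\geq u$.
Then there are a chart $\bbA^d$, a set $S$ of at least $u$ of its coordinates, a field $C'$ and an open polydisc $\Omega\subseteq\bbA^S_{C'}$ with the following property.
For every $C''/C'$, every $C''$-point of $\Omega$ lifts to a $C''$-point of $Z\cap\bbA^d$.
\end{lemma}
\begin{proof}
The diamond $Z$ is spatial and proper, so $\dim Z\leq\on{dim.trg}Z$, see \cite[\S21 and the proof of Theorem 22.11]{Sch17}.
Hence $Z$ has a geometric point $z$ whose completed algebraically closed residue field $C'$ has topological transcendence degree at least $u$ over $C$.
Take a chart containing $z$.
Let $S$ be a minimal set of coordinates such that the algebraic closure of $C(z_S)$ is dense in $C'$. Then $|S|\geq u$.

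By minimality there is $\delta>0$ such that each $z_a$ with $a\in S$ has distance at least $\delta$ from the algebraic closure of $C(z_{S\setminus a})$.
Let $f\in C[x_S]$.
Specializing the other variables and factoring in $x_a$, we see that the divided derivatives satisfy $|\partial_a^{[k]}f(z_S)|\leq\delta^{-k}|f(z_S)|$.
We apply this to one variable after another and use Taylor's formula.
This gives $|f(w)|=|f(z_S)|$ for every $C''$-point $w$ of the open polydisc $\Omega$ of radius $\delta$ around $z_S$.
So $z_S\mapsto w$ extends to an isometric $C$-embedding $C'\to C''$. The image of $z$ is the required lift.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cost}]
Consider the stack of modifications of type $\lambda'$ from a point of $\cB^{b'}$ to a point of $\cB^b$.
Its fibers over $\cB^{b'}$ have dimension at most $d_{\lambda'}$, so it has dimension at most $d_{\lambda'}-d_{b'}$.
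The space $\Gr_{\lambda'}(b)^{b'}$ is a $\widetilde J_b$-torsor over it, so it has dimension at most $d_{\lambda'}-d_{b'}+d_b$.
This proves (1), and also (2) when $d_{b'}\neq d_b$.

If $t=0$, then $\dim\Gr_\lambda(b)^{b'}=d_\lambda$, and Lemma \ref{lem:generic}(1) gives $\bar\nu_{b'}=\sigma:=(\bar\nu_b-\bar\lambda)^+$.
For non-basic $b$ this forces $d_{b'}<d_b$, which finishes (2).
It also proves (3) for $t=0$.
For $t\geq1$, Lemma \ref{lem:generic}(2) gives $\bar\nu_{b'}\leq\sigma+\bar\lambda+\bar\lambda^*$. This proves (3) outside inner type $A$.

In inner type $A$, the space $Y=\Gr_{\leq\lambda}(b)$ is a Grassmannian of dimension $d=d_\lambda$, and its standard charts are spaces of matrices.
If two matrices differ in at most $t$ entries, the two subspaces meet in codimension at most $t$.
The two lattices are then in a relative position bounded by $(t,0,\dots,0,-t)$ at one embedding of $F$, and agree at the others.
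By Lemma \ref{lem:generic}(2), the coordinates of the two Newton points differ by at most $t$.

Let $Z\subseteq Y$ be the closed subset where the Newton point is not $\leq\sigma+t\one$.
If (3) fails, then $Z$ contains $\Gr_\lambda(b)^{b'}$, so $\dim Z\geq d-t$.
Take $S$ and $\Omega$ as in Lemma \ref{lem:fat}.
Every matrix lying over $\Omega$ differs from a point of $Z$ in at most $t$ entries, so its Newton point is not $\leq\sigma$.
These matrices form a non-empty open subset of $Y_{C'}$, which contradicts Lemma \ref{lem:generic}(1).
\end{proof}

\subsection{Connected components.}\label{sec:pi0}

\begin{theorem}\label{thm:connected}
If all coordinates of $\bar\lambda-\bar\nu_b$ are positive, then $X_K(b,\lambda)$ and $X_K^\circ(b,\lambda)$ are non-empty and connected.
\end{theorem}

We first prepare the case in which $J$ is compact.
By Kneser's classification we are then in inner type $A$.
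The stack $\cB$ classifies rank $n$ bundles on the curve of $F$ with determinant $\cO(a)$, where $a$ is prime to $n$.
Define $0<n'<n$ and $a'$ by $an'-a'n=1$, and let $n''=n-n'$ and $a''=a-a'$.
Put
\[\cE=\cO(a/n),\qquad \cE'=\cO(a'/n'),\qquad \cE''=\cO(a''/n''),\]
and let $b_0$ be the point $\cE'\oplus\cE''$ of $\cB$. Then $d_{b_0}=a''n'-a'n''=1$.

The point $b_0$ is the least non-basic point of $\cB$.
Indeed, take a vertex of a non-basic polygon and form the triangle that it spans with $(0,0)$ and $(n,a)$.
Choose a lattice point of this triangle, off the base, that is nearest to the base.
By Pick's formula it spans a triangle of area $1/2$ with the base, so it is $(n'',a'')$.
By the closure relations \cite[Theorem 1.1]{Vie24}, every open substack of $\cB$ that contains a non-basic point contains $b_0$.

\begin{lemma}\label{lem:local}
Suppose that $J$ is compact and that $K\subseteq J$ is open and normal.
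Let $W$ be a diamond with an action of a pro-$p$ group $K_1$, and let $g:[W/K_1]\to\cB$ be cohomologically smooth.
If $W^\sst$ is connected and $b_0$ is in the image of $g$, then $W_K$ is connected.
\end{lemma}
\begin{proof}
We start with the Banach--Colmez space $V=\on{Ext}^1(\cE'',\cE')$.
The bundle $\cH om(\cE'',\cE')$ is $\cO(-1/n'n'')$. So $V=\bbA^1/F'$, where $F'/F$ is unramified of degree $n'n''$.
Every non-split extension is semistable, by the minimality of $b_0$. Hence $V^\sst=V\setminus0$, and this is connected.

Let $Z$ be the space of exact sequences $0\to\cE'\to\cE\to\cE''\to0$ compatible with determinants.
It is a $J$-torsor over $V\setminus0$.
Every fraction strictly between $a'/n'$ and $a''/n''$ has denominator at least $n$.
So every non-zero map $\cE'\to\cE$ is the inclusion of a subbundle, and the quotient is stable.
Hence $Z$ is also a torsor under $J''=\on{SL}_1(\on{End}\cE'')$ over $\on{Hom}(\cE',\cE)\setminus0$.
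The latter is a punctured perfectoid open disc, so it is connected.

For $K''\subseteq J''$ open and normal, the finite set $\pi_0(Z/(K\times K''))$ therefore carries commuting transitive actions of $J$ and $J''$.
Thus it is a torsor under a common quotient of these groups.
Both groups are pro-solvable.
By \cite{Rie70} their abelianizations have orders $(q^n-1)/(q-1)$ and $(q^{n''}-1)/(q-1)$, where $q$ is the residue cardinality of $F$.
These orders are coprime, since $n$ and $n''$ are.
So the common quotient is trivial, and $V_K$ is connected.

Let $U\subseteq V$ be the image of a disc around $0$ in $\bbA^1$. These sets form a neighborhood basis of $0$, and $U\setminus0$ is connected.
The sets $p^{-nk}U$ exhaust $V$, so the finite cover $(p^{-nk}U)_K$ is connected for large $k$.
The element $(p^{n''},p^{-n'})\in J_{b_0}$ acts on $V$ by $p^{\pm n}$, and its action lifts to $V_K$. Hence $U_K$ is connected.

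Let $j:\cB^\sst\to\cB$ be the inclusion, and let $\cL$ be the local system of $\mathbb F_\ell$-valued functions on $J/K$.
The chart $[V/J_{b_0}]\to\cB$ is cohomologically smooth \cite[Theorem V.3.7]{FS21}.
By smooth base change, the stalk of $R^0j_*\cL$ at $b_0$ injects into $\varinjlim_UH^0(U_K,\mathbb F_\ell)$. So it consists of the constants.

Now let $s$ be the characteristic function of one of the finitely many components of $W_K$.
After shrinking $K_1$, it is a section of $\cL$ on $[W^\sst/K_1]$.
By smooth base change it is a section of $g^*R^0j_*\cL$.
Hence it equals a constant near a point lying over $b_0$.
Since $g$ is open, this neighborhood meets $W^\sst$.
Since $W^\sst$ is connected, $s$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connected}]
Both spaces are non-empty by Theorem \ref{thm:GL}.
By \cite[Theorem 1.14(b)]{GLX22}, Theorem \ref{thm:main}(1) holds for groups whose adjoint group has no anisotropic factor.
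So if $J$ is not compact, then $\Sht^+$ is connected, and so is $X_K(b,\lambda)$.

Suppose that $J$ is compact. We may take $K$ normal.
By Theorem \ref{thm:GL}, the group $J/K$ is transitive on $\pi_0(X_K(b,\lambda))$.
It is therefore enough to find a map $W\to\Gr_{\leq\lambda}(b)$ with $W_K$ non-empty and connected.
If $b$ is basic we take $W=\Gr_\lambda(b)$.
For $K_1\subseteq J_b$ open and pro-$p$, the stack $[W/K_1]$ is \'etale over the open Hecke stack, so it is cohomologically smooth over $\cB$.
Its image contains $b_0$, by Lemma \ref{lem:generic}(3) applied to $(b_0,\lambda^*)$.
So Lemma \ref{lem:local} applies.

If $b$ is not basic, regard $\theta=\bar\lambda-\bar\nu_b$ as a function on $\{0,\dots,n\}$ that vanishes at both ends.
Choose a break $k$ of $\nu_b$ that minimizes $\theta_k/(k(n-k))$.
Let $\tau$ be the function that is linear on $[0,k]$ and on $[k,n]$, and agrees with $\theta$ at $0$, $k$ and $n$.
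We have $\tau_i\leq\theta_k\cdot i(n-i)/(k(n-k))$, so $\tau\leq\theta$ at the breaks of $\nu_b$.
On the intervals cut out by the breaks, $\theta$ is concave and $\tau$ is linear. So $\tau\leq\theta$ everywhere.
This says that Theorem \ref{thm:GL} applies to the maximal Levi $L$ attached to $k$.

Write $\cE_b=\cV_1\oplus\cV_2$ accordingly, where $\cV_1$ has the larger slopes.
Choose a $C$-point $\cV_1'\oplus\cV_2'$ of $\Gr_{L,\lambda}(b)$ with both summands semistable.
Its Newton point is $-\tau$, so $\cV_1'$ has smaller slope than $\cV_2'$.
Let $W$ be the fiber of \eqref{eq:levi} over this point.
Put $\cH=\cH om(\cV_2,\cV_1)$ and $\cH'=\cH om(\cV'_2,\cV'_1)\subseteq\cH$.
Then $W=H^0(\cH/\cH')$, and $W\to\cB$ factors through the boundary map in
\[0\to H^0(\cH)\to H^0(\cH/\cH')\to H^1(\cH')\to0 .\]
Modulo a locally profinite group, the space of extensions $W'=H^1(\cH')$ is the chart of $\cB$ at the non-basic point $\cV_1'\oplus\cV_2'$ \cite[Theorem V.3.7]{FS21}.
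So its image contains $b_0$, and its non-basic locus has smaller dimension.
By Lemma \ref{lem:local}, $W'_K$ is connected.
The space $W_K$ is a torsor over $W'_K$ under the connected group $H^0(\cH)$, so it is connected too.

It remains to pass to the open cell.
Let $D\to\Gr_{\leq\lambda}$ be a Demazure variety for the preimage of $\Gr_{\leq\lambda}$ in the affine flag variety \cite[\S19.3]{SW20}.
It is an iterated $\bbP^1$-bundle.
The map is a composite of proper surjections whose fibers are points, projective lines or flag varieties.
So $D_K$ is connected, and it is cohomologically smooth.
The part lying over the boundary of $\Gr_{\leq\lambda}$ has smaller dimension.
Its complement is connected and dense, and it surjects onto $X_K^\circ(b,\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
For an arbitrary HN-irreducible datum, all the spaces $\Sht^+/K$ are connected, by Theorem \ref{thm:connected} and the product decomposition.
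Let $U\subseteq\Sht^+$ be open and closed.
The stabilizer in $K$ of the part of $U$ lying over a point of $\Sht^+/K$ is open, and it is locally constant in the point.
So $U$ descends to a finite level, and $\Sht^+$ is connected.
By \eqref{eq:push}, there is an equivariant map $\Sht_\infty\to\underline{G(\Q_p)_\circ}$ with connected fibers.
\end{proof}

\section{Connectivity of the period morphism.}

\subsection{Hecke operators.}\label{sec:hecke}
Let $\cB\xleftarrow{h}\Hk_{\leq\lambda}\xrightarrow{h'}\cB'$ be the Hecke correspondence whose fiber over $b\in\cB'$ is $\Gr_{\leq\lambda}(b)$. We put
\[H_\lambda\cM=h'_!(\cS_\lambda\otimes h^*\cM),\qquad\langle\cM_1,\cM_2\rangle=R\Gamma_c(\cB,\cM_1\otimes\cM_2).\]
The functor $H_\lambda$ preserves $D^{\leq0}$. The projection formula gives
\begin{equation}\label{eq:adj}
\langle\cM',H_\lambda\cM\rangle=\langle H_{\lambda^*}\cM',\cM\rangle .
\end{equation}
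The cohomology sheaves of $H_\lambda\Lambda$ come from the classifying stack of the connected group $L^+G$.
So they are constant, with the finite free values $H^j(\Gr_{\leq\lambda},\cS_\lambda)$.
The top one is $\Lambda$, in degree $0$.

For an open pro-$p$ subgroup $K\subseteq J$, let $P_K$ be the $!$-pushforward of $\Lambda$ along the \'etale map $[*/K]\to\cB$.
Then $\langle P_K,\cM\rangle$ is the complex of $K$-invariants of the basic stalk of $\cM$.
We let $\cN$ be the fiber of the counit $P_K\to\Lambda$.

\begin{lemma}\label{lem:meanzero}
There is an integer $e\geq1$, depending only on $G$, such that each cohomology group of $\langle\Lambda,\cN\rangle$ is killed by a power of $e$ that is independent of $m$.
\end{lemma}
\begin{proof}
The stratum $\cB^b$ contributes to $R\Gamma_c(\cB,\Lambda)$ in degrees $\leq-2d_b$. So only finitely many strata matter in each degree.
On $[*/J_b]$, the functor $R\Gamma_c$ is smooth group homology \cite[\S4.2]{HKW22}.
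By \cite[Corollaries 1.7, 1.8]{HI24}, we have $R\Gamma_c(\widetilde G_b^{>0},\Lambda)=\delta_b^{-1}[-2d_b]$.
Here $\delta_b$ is the transfer to $G_b$ of the modulus character of the parabolic attached to $\nu_b$.
So $R\Gamma_c(\cB^b,\Lambda)$ is a shift of the homology of $J_b$ with coefficients in $\delta_b^{\pm1}$.

Let $b$ be non-basic, and let $\eta$ be the sum of the coroots of the unipotent radical of this parabolic.
The central element $\eta(p)\in J_b$ acts on the coefficients by $p^{\pm d_\eta}$, with $d_\eta>0$.
So the homology is killed by $p^{d_\eta}-1$. Only finitely many $\eta$ occur.

The group $J$ acts on its building, which is contractible, with a closed alcove as strict fundamental domain.
So its homology is computed by a spectral sequence from that of its standard parahoric subgroups.
The zeroth homology groups contribute the homology of the alcove, which is $\Lambda=\langle\Lambda,P_K\rangle$.
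The higher ones are killed by the prime-to-$p$ parts of the pro-orders.
Only finitely many groups $J$ occur, and we let $e$ be the product of all the integers that appeared.
\end{proof}

The complexes below depend on $m$, and sometimes on an auxiliary level $K'$. They are uniformly bounded above.
We write $v(M)\geq k$ if, for each $j>-k$, the group $H^j(M)$ is killed by a power of $e$ independent of $m$ and $K'$.
When $\ell\nmid e$ this just says that $M\in D^{\leq-k}$.
The condition is stable under extensions, and $v(M\otimes M')\geq v(M)+v(M')$.
For a complex $\cM$ on $\cB$, let $v_b(\cM)$ be the value of $v$ on its stalk at $b$.
Stratifying $\cB$, respectively $\Gr_{\leq\lambda}(b)$, we get
\begin{align}
v(\langle\cM_1,\cM_2\rangle)&\geq\min_b\big(v_b(\cM_1)+v_b(\cM_2)+2d_b\big),\label{eq:pair}\\
v_b(H_\lambda\cM)&\geq\min_{b'}\big(v_{b'}(\cM)+2t_\lambda(b,b')\big).\label{eq:step}
\end{align}

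Write $\mu=\lambda_1+\dots+\lambda_u$ with $u=\|\mu\|$ and with each $\lambda_k$ fundamental.
We take $\cN$ on $\cB_{\kappa(b)-\mu}$, and we put
\[\cN_k=H_{\lambda_k}\cdots H_{\lambda_1}\cN .\]
These complexes lie in $D^{\leq1}$.
By \eqref{eq:adj}, the complex $\langle\Lambda,\cN_{k+1}\rangle$ is a finite extension of shifts of $\langle\Lambda,\cN_k\rangle$. So Lemma \ref{lem:meanzero} gives
\begin{equation}\label{eq:meanzero}
v(\langle\Lambda,\cN_k\rangle)=\infty\quad\text{for all }k.
\end{equation}

\begin{lemma}\label{lem:translate}
Consider an arbitrary HN-irreducible datum.
Suppose that $v_b(\cN_u)\geq r$ for each of its $\Q_p$-simple factors and for all open pro-$p$ subgroups $K$. Then $r(b,\mu)\geq r$.
If $\mu$ is minuscule and $\ell$ divides none of the integers $e$, the same conclusion holds with $\Lambda$-coefficients.
\end{lemma}
\begin{proof}
Let $\cS$ be the convolution of the $\cS_{\lambda_k}$.
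The stalk of $\cN_u$ at $b$ is the fiber of the trace map
\[R\Gamma_c(X_K(b,\mu),\cS)\to R\Gamma_c(\Gr_{\leq\mu},\cS).\]
Both complexes lie in $D^{\leq0}$. So by the K\"unneth formula, the bound on the fiber passes to the product of the factors.
We dualize, take the limit over $m$ and invert $\ell$.
This shows that pullback, with coefficients in $\mathbb D\cS$, is bijective in degrees $<r$ and injective in degree $r$.
By the geometric Satake equivalence, $\cS_\mu$ is a direct summand of $\cS$ after inverting $\ell$. If $\mu$ is minuscule, the two are equal.
A general compact open subgroup of $G^\scn(\Q_p)$ contains an open normal pro-$p$ subgroup that is a product, and we take invariants under the finite quotient.
By \eqref{eq:push} and Theorem \ref{thm:connected}, this accounts for all components of all $\Sht_K$.
\end{proof}

\subsection{The basic case.}\label{sec:basic}
By Lemma \ref{lem:translate}, the following statement implies Theorem \ref{thm:basic}(1).

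\begin{theorem}\label{thm:gap}
For all $k$ and $b$ we have $v_b(\cN_k)\geq k-d_b$.
\end{theorem}
\begin{proof}
For $k=0$, the basic stalk of $\cN$ sits in degree $0$ and the other stalks sit in degree $1$. So the claim holds.
Assume it for $k$, and let $\lambda=\lambda_{k+1}$.
If $b$ is not basic, then \eqref{eq:step} and Proposition \ref{prop:cost}(2) give $v_b(\cN_{k+1})\geq k+1-d_b$.

Let $b$ be basic, and let $K'\subseteq J_b$ be open and pro-$p$.
Let $\cM$ be the fiber of the composite
\[H_{\lambda^*}P_{K'}\to H_{\lambda^*}\Lambda\to\Lambda .\]
The stalk of $H_{\lambda^*}P_{K'}$ at $b'$ lies in $D^{\leq0}$.
On its zeroth cohomology, the composite is the trace map
\[H_c^{2d_\lambda}(X^\circ_{K'}(b',\lambda^*),\Lambda)\to\Lambda .\]
If $b'$ is basic, this map is bijective by Theorem \ref{thm:connected}, so $\cM_{b'}\in D^{\leq-1}$.
If $d_{b'}=1$, it is surjective by Lemma \ref{lem:generic}(3), so $\cM_{b'}\in D^{\leq0}$.
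For every $b'$ we have $\cM_{b'}\in D^{\leq1}$.
Thus $v_{b'}(\cM)\geq1-d_{b'}$ in all cases.

By \eqref{eq:pair} and the induction hypothesis, $v(\langle\cM,\cN_k\rangle)\geq k+1$.
By \eqref{eq:adj} there is a distinguished triangle
\[\langle\cM,\cN_k\rangle\to\langle P_{K'},\cN_{k+1}\rangle\to\langle\Lambda,\cN_k\rangle .\]
So \eqref{eq:meanzero} shows that the $K'$-invariants of the stalk of $\cN_{k+1}$ at $b$ satisfy $v\geq k+1$.
The exponents do not depend on $K'$, and we let $K'$ shrink.
\end{proof}

\subsection{The general case.}\label{sec:general}

\begin{theorem}\label{thm:blocks}
Suppose that $\mu=\beta_1+\dots+\beta_a+\mu'$ is a sum of dominant cocharacters, with $\bar\beta_j\geq N\one$ for all $j$ and with $\bar\mu'\geq\bar\nu_b$.
Then $v_b(\cN_u)\geq2a$ for a suitable ordering of the $\lambda_k$.
\end{theorem}
\begin{proof}
Put $\sigma_k=\bar\lambda_1+\dots+\bar\lambda_k$.
We order the $\lambda_k$ so that $\sigma_{k_j}=\bar\beta_1+\dots+\bar\beta_j$ for indices $0=k_0<\dots<k_a$.
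Every fundamental cocharacter has a coordinate less than $N$, so $k_j\geq2j$.
We prove the following claim by induction on $k$, for all $b$ and all $0\leq j\leq a$:
\[\text{if } k\geq k_j\text{ and }\bar\nu_b\leq\sigma_k-\sigma_{k_j},\text{ then }v_b(\cN_k)\geq2j .\]
The theorem is the case $k=u$ and $j=a$.

If $k=k_j$, then $b$ is basic and Theorem \ref{thm:gap} applies.
Let $k>k_j$.
The element $\sigma_{k-1}-\sigma_{k_j}$ is dominant and at least $\bar\nu_b-\bar\lambda_k$.
Take $b'$, and let $t=t_{\lambda_k}(b,b')$.
If $t\leq j$, then Proposition \ref{prop:cost}(3) gives
\[\bar\nu_{b'}\leq\sigma_{k-1}-\sigma_{k_j}+tN\one\leq\sigma_{k-1}-\sigma_{k_{j-t}} .\]
So $v_{b'}(\cN_{k-1})\geq2(j-t)$ by induction.
If $t>j$, the same inequality holds because $\cN_{k-1}\in D^{\leq1}$.
The claim now follows from \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GLn}(1)]
Take $a=\lfloor c\rfloor$ and $\beta_j=(1,0,\dots,0,-1)$, so that $\bar\beta_j=\one$.
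The remainder $\mu'$ is dominant by hypothesis if $n\geq3$. If $n=2$, it is dominant because $\mu_1-\mu_2\geq2c$.
Now apply Theorem \ref{thm:blocks} and Lemma \ref{lem:translate}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}(2)]
We work on one simple factor and write $c=c(b,\mu)$.
Let $0<x\leq y$ be the least and the largest coordinate of any $\bar\lambda$ with $\lambda$ fundamental.
Put $w=\lceil N/x\rceil$ and $a=\lfloor c/(wy)\rfloor$.
We have $uy\geq c$, so $u\geq aw$.
We let $\beta_1,\dots,\beta_a$ be the sums of disjoint sets of $w$ of the $\lambda_k$.
Then $\bar\beta_j\geq N\one$ and $\bar\mu'\geq\bar\mu-c\one\geq\bar\nu_b$, so $v_b(\cN_u)\geq2a$.
Theorem \ref{thm:connected} also gives $v_b(\cN_u)\geq0$, and it shows that the trace map in the proof of Lemma \ref{lem:translate} is bijective on $H^0$.
Since $H^{-1}(\Gr_{\leq\mu},\cS)=0$, we get $v_b(\cN_u)\geq1$. Therefore
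\[v_b(\cN_u)\geq\max(1,2a)\geq c/(wy).\]
The numbers $N$, $x$ and $y$ depend only on the Dynkin diagram of an absolutely simple factor and on the Galois action on it.
We conclude by Lemma \ref{lem:translate}.
\end{proof}

\subsection{Upper bounds.}\label{sec:upper}
We exhibit non-zero classes in the kernel of $\pi^*_{\on{GM}}$.
Such a class on one simple factor gives one on the product, so we keep our standing assumptions.
Let $V_\mu$ be the representation of the dual group with highest weight $\mu$.

\begin{proposition}\label{prop:upper}
Let $i$ be a break of $\nu_b$, and let $\eta$ be a weight of $V_\mu$ with $\bar\eta_i<\bar\nu_{b,i}$.
Then $\pi_{\on{GM}}^*$ is not injective in degree $\langle2\rho,\mu-\eta\rangle$.
\end{proposition}
\begin{proof}
Trivialize the Harder--Narasimhan reduction of $\cE_b$ at $\infty$.
Stratify $\Gr_{\leq\mu}(b)$ by the semi-infinite orbits $S_{\eta'}$ of the Borel opposite to the standard one, labeled so that $S_\mu$ is open.
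The union $Z$ of the $S_{\eta'}$ with $\eta'\leq\eta$ is closed \cite[\S VI.3]{FS21}.
On $S_{\eta'}$, the modified bundle inherits a reduction to the maximal parabolic attached to $i$.
Its degree is a positive multiple of $\bar\nu_{b,i}-\bar\eta'_i$.
So no point of $Z$ is admissible.

With $\ell$-adic coefficients, $R\Gamma_c(S_{\eta'},\cS_\mu)$ is concentrated in the even degree $-\langle2\rho,\mu-\eta'\rangle$. Its rank is the multiplicity of $\eta'$ in $V_\mu$ \cite[Chapter VI]{FS21}.
Hence $H^*(\Gr_{\leq\mu},\cS_\mu)\to H^*(Z,\cS_\mu)$ is surjective, and its target has positive rank in degree $-\langle2\rho,\mu-\eta\rangle$.
Dually, some non-zero class of degree $\langle2\rho,\mu-\eta\rangle$ in $\IH^*(\Gr_{\leq\mu})$ is supported on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GLn}(2)]
The break points of the Newton polygon are integral, so $c$ is an integer.
Since $\mu_i-\mu_{i+1}\geq c+1$, the cocharacter $\eta=\mu-(c+1)\alpha_i^\vee$ is a weight of $V_\mu$.
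By Proposition \ref{prop:upper}, injectivity fails in degree $2c+2$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}(2)]
We work on a factor where $c=c(b,\mu)$ is attained, and we put $\theta=\bar\mu-\bar\nu_b$.

Suppose that $b$ is not basic.
If $i$ is not a break of $\nu_b$, then $\langle\alpha,\theta\rangle\geq0$ for $\alpha\in i$.
This gives $\theta_j/|j|\leq2\theta_i/|i|$, and so $\theta_j\leq6\theta_i$, for every orbit $j$ adjacent to $i$.
Walking from a minimum of $\theta$ to the nearest break, we find a break $i$ with $\theta_i\leq6^{|\Delta|}c$.
Let $a=\min(u,\lfloor\theta_i\rfloor+1)$ and
\[\eta=\mu-\sum_{k\leq a}(\lambda_k+\lambda_k^*).\]
This is a weight of $\bigotimes_kV_{\lambda_k}$, hence of $V_\mu$.
The coordinates of $\bar\lambda_k+\bar\lambda_k^*$ are positive integers, and $\eta=w_0\mu$ if $a=u$.
In either case $\bar\eta_i<\bar\nu_{b,i}$.
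The degree $\langle2\rho,\mu-\eta\rangle$ is at most $4|\Delta|ya$, so Proposition \ref{prop:upper} gives the bound.

Suppose that $b$ is basic, and let $d=d_\mu$. Then $d\leq2|\Delta|uy$ and $c\geq ux$.
So it is enough to show that $\IH^{2d}(X)=0$ for $X=X_K(b,\mu)$, or dually that $H^0_c(X,\cH^{-2d}\cS_\mu)=0$.
The sheaf $\cH^{-2d}\cS_\mu$ embeds in $R^0j_{\mu*}\Lambda$, and $X^\circ_K(b,\mu)$ is connected and dense in $X$.
So a non-zero section has full support, and we only need that $X$ is not quasicompact.
If it were, then $J/K$ would be finite, and the admissible locus would be open and closed, hence all of $\Gr_{\leq\mu}$.
But when $J$ is compact, the non-basic point $b_0$ of \S\ref{sec:pi0} occurs in $\Gr_{\leq\mu}(b)$.
\end{proof}

\subsection{The first cohomology of basic local Shimura varieties.}\label{sec:H1}
We now prove Theorem \ref{thm:basic}(2).
By Theorem \ref{thm:gap} and Lemma \ref{lem:translate}, we may assume that $\mu$ is fundamental and minuscule, and we must show that $v_b(H_\mu\cN)\geq2$.
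Let $\cB\leftarrow\Hk_\mu\to\cB'$ be the Hecke correspondence.
Since $G$ is not of inner type $A$, the groups $J$ and $J'$ of the two basic strata are not compact.

\begin{lemma}\label{lem:codim2}
Every non-basic $b'\in B(G)$ has $d_{b'}\geq2$.
\end{lemma}
\begin{proof}
Let $i$ be a break of $\nu_{b'}$, with maximal Levi $M$, and write $2\rho-2\rho_M=n_i\omega_i$.
Let $f$ be the order of $\omega_i$ modulo the root lattice.
The positive number $\bar\nu_{b',i}$ is the pairing of $\omega_i$ with an element of $\pi_1(M)$. So it is at least $1/f$, and $d_{b'}\geq n_i/f$.
It is enough to check that $n_i>f$.
For $\alpha\in i$ we have $n_i=2-\langle2\rho_M,\alpha^\vee\rangle$.
This is at least $3$, except in type ${}^2A_2$, where $n_i=2$ and $f=1$.
We have $f\leq2$, with two exceptions.
In type $E_6$ we have $f\leq3$ and $n_i\geq7$. At the spin nodes of $D_n$ we have $f\leq4$ and $n_i=2n-2$.
\end{proof}

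Let $\cK=L^+G^\der$, and let $\cK'$ be its conjugate in relative position $\mu$.
Choose an Iwahori subgroup $\cI\subseteq\cK\cap\cK'$.
The loop group $LG^\der$ acts, by regluing, on the stack of points of $\cB$ with a trivialization at $\infty$ compatible with the determinant.
For a parahoric $\cP\supseteq\cI$, let $\cB_\cP$ be the quotient of this stack by $\cP$.
Then $\cB_\cK=\cB$, $\cB_{\cK'}=\cB'$ and $\cB_{\cK\cap\cK'}=\Hk_\mu$.
The stack $\cB_\cI$ is a full flag bundle over both $\cB$ and $\cB'$, of some dimension $D$.
The fibers $\cK/\cI$ and $\cK'/\cI$ over the basic points are torsors, under $J$ and $J'$, over dense open substacks of $\cB_\cI$.

In the absolutely simple factor that carries $\mu$, let $s$ be the simple affine reflection that is not in $\cK$. Define $s'$ likewise for $\cK'$.
These are distinct special nodes.
Two such nodes are adjacent only if $\Gr_\mu$ is a projective space, so $s$ and $s'$ commute.
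Put $\cY=\cB_{\cP_{s,s'}}$, which has dimension $D-2$. Then
\begin{equation}\label{eq:square}
\cB_\cI=\cB_{\cP_{s'}}\times_\cY\cB_{\cP_s}
\end{equation}
is a fiber product of two $\bbP^1$-bundles. The first maps to $\cB$ and the second maps to $\cB'$.
So a geometric point $y$ of $\cY$ gives two projective lines $l_y\to\cB$ and $l'_y\to\cB'$.

Let $\fg$ be the Lie algebra of $J$, which is simple over $\Q_p$.
A semistable $C'$-point of $l_y$ determines, up to $J$, a line in $\fg\otimes C'$. This is the highest root line, in the factor carrying $\mu$, of the flag at $\infty$.
Call the point \emph{special} if this line lies in a hyperplane defined over $\Q_p$.
This is a closed condition, because these hyperplanes form a compact set.
Call $l_y$ \emph{general} if all its points are semistable and one of them is not special.
This is an open condition on $y$. We make the same definitions for $l'_y$.

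\begin{lemma}\label{lem:general}
The locus $\cZ_1\subseteq\cY$ where one of the two lines is not general has dimension at most $D-3$.
The locus $\cZ_2\subseteq\cZ_1$ where one of them has no semistable point has dimension at most $D-4$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:codim2}, the part of $\cB_\cI$ over the non-basic locus of $\cB$ or of $\cB'$ has dimension at most $D-2$. This gives the second claim.
For the first, it remains to show that the preimage of $\cZ_1$ in $\cK/\cI$ has dimension less than $D$.
By Lemma \ref{lem:fat}, it is enough to show that each of our open conditions is dense in $\cB_\cI$, after base change to any $C'$.
By symmetry we only treat $l_y$.

The highest root lines of the chosen factor span an ideal of $\fg\otimes C'$, and no rational hyperplane contains this ideal.
So each rational hyperplane cuts out a proper Zariski closed subset of $\cK/\cI$.
Hence the Gauss point of a polydisc in $\cK/\cI$ is never special.

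For semistability we use the dimension count of Caraiani and Scholze \cite[\S4.2]{CS17}.
The space of modifications $\cE_{b'}\dashrightarrow\cE_b$ of type $\mu$ is pro-\'etale over $\Gr_{\mu^*}(b')$, since $b$ is basic.
So its points have residual transcendence degree at most $d_\mu$ over $C'$.
It is also a torsor over $\Gr_\mu(b)^{b'}$ under a group containing $\widetilde G^{>0}_{b'}$.
The latter group has a point of residual transcendence degree at least $d_{b'}$, because $H^0(\cO(a/h))$ surjects onto $B^+_{\on{dR}}/\xi^a$.
Thus the non-basic points of $\Gr_\mu(b)$ have residual transcendence degree at most $d_\mu-2$.
Their preimages in $\cK'/\cI$ have residual transcendence degree at most $D-2$.
In $\cK'/\cI$ the lines $l_y$ are the fibers over $\cK'/\cP_s$, which has dimension $D-1$.
So the line over the Gauss point of any polydisc in $\cK'/\cP_s$ is entirely semistable.
\end{proof}

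The next argument is an elementary instance of geometric Sen theory.

\begin{lemma}\label{lem:bertini}
If $l=l_y$ is general, then $l_K$ is connected for every compact open $K\subseteq J$.
\end{lemma}
\begin{proof}
After enlarging $C'$, we choose a coordinate $z$ on $l$ such that $z=0$ is not special.
After an inner twist, the bundle at $z=0$ is trivial.
The bundle at $z$ is obtained from it by regluing along $\exp(z\xi^{-1}x)$.
Here $x\in\fg\otimes B^+_{\on{dR}}(C')$ is a root vector whose reduction $\bar x$ spans the highest root line.

Let $V$ be an algebraic representation over $\Q_p$.
Suppose that $w\in V$ extends to a section of the associated local system on a disc $U$ around $0$.
We claim that $\bar xw=0$.
Expanding the section at $\infty$ gives an element of $\xi^{-k}V\otimes\mathbb B^+_{\on{dR}}(U)$ for some $k$.
By the Poincar\'e lemma \cite[Corollary 6.13]{Sch13}, we have $\mathbb B^+_{\on{dR}}(U)=B^+_{\on{dR}}(C')$. So this element is the constant $w$.
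Thus $\exp(-z\xi^{-1}x)w$ lies in $V\otimes B^+_{\on{dR}}(C')$ for all small $z\in\Z_p$.
This expression is a polynomial in $z$, so its linear coefficient lies there too. The claim follows.

Let $H\subseteq J$ be the closure of the image of de Jong's fundamental group of $l$ \cite[Theorem 4.2]{dJ95}, and let $\fh$ be its Lie algebra.
We have $\pi_0(l_K)=H\backslash J/K$, and we show that $H=J$.
The projective line has no non-trivial finite \'etale covers and no non-trivial $\Z$-torsors.
So $H$ has no non-trivial profinite quotient and no non-trivial continuous character to $\Q_p^\times$.

If $\fh=0$, then $H$ is discrete, and the local systems are trivial on a small disc.
The claim for $V=\fg$ then gives $\bar x=0$, which is false.
So $\fh\neq0$.
The group $H$ fixes the line $\det\fh\subseteq\wedge^{\dim\fh}\fg$ pointwise.
By the claim, $\bar x$ normalizes $\fh\otimes C'$.
The normalizer of $\fh$ is a rational subspace, so it is all of $\fg$. Hence $\fh=\fg$, and $H$ is open.
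By a theorem of Tits \cite{Pra82}, every proper open subgroup of $J$ is compact.
Since $H$ has no non-trivial profinite quotient, $H=J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basic}(2)]
Let $K'\subseteq J'$ be open and pro-$p$, and let $\cN'$ be the fiber of $P_{K'}\to\Lambda$ on $\cB'$.
Let $A$ and $A'$ be the pushforwards to $\cY$ of $\cN[2]$ and $\cN'[2]$ along the two $\bbP^1$-bundles.
The stalk $A_y$ is the fiber of
\[R\Gamma_c((l_y)_K,\Lambda)[2]\to R\Gamma(l_y,\Lambda)[2].\]
It always lies in $D^{\leq1}$.
It lies in $D^{\leq0}$ if $l_y$ has a semistable point.
By Lemma \ref{lem:bertini}, it lies in $D^{\leq-1}$ if $l_y$ is general.
The same holds for $A'$.
So $A\otimes A'$ lies in $D^{\leq-2}$ off $\cZ_1$, in $D^{\leq0}$ off $\cZ_2$, and in $D^{\leq2}$ everywhere.
By \eqref{eq:square} and Lemma \ref{lem:general},
\[R\Gamma_c(\cB_\cI,\cN\otimes\cN')[2D]=R\Gamma_c(\cY,A\otimes A')[2D-4]\in D^{\leq-2}.\]

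The map $\cB_\cI\to\Hk_\mu$ is a flag bundle.
So the left side is an extension of $\langle\cN',H_\mu\cN\rangle$ by copies of its shifts by positive even integers.
The two complexes therefore have the same top degree, and $\langle\cN',H_\mu\cN\rangle\in D^{\leq-2}$.
By \eqref{eq:meanzero} we get $v(\langle P_{K'},H_\mu\cN\rangle)\geq2$.
Letting $K'$ shrink gives $v_b(H_\mu\cN)\geq2$.
Finally, a flag variety has no $H^1$, so $H^1(X,\Q_\ell)=0$.
\end{proof}

\end{document}
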